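\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\pP}{{\mathbb P}}
\newcommand{\aA}{{\cal A}}
\newcommand{\DD}{{\cal D}}
\newcommand{\EE}{{\cal E}}
\newcommand{\GG}{{\cal G}}
\newcommand{\KK}{{\cal K}}
\newcommand{\TT}{{\cal T}}
\newcommand{\PPPP}{{\mathfrak P}}
\newcommand{\dd}{{\textup d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
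\numberwithin{equation}{section}

\begin{document}
\title{Mixing of Gibbs measures for the nonlinear Schr\"odinger and wave equations with finitely many modes kicked at random times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\textbf{Abstract.} We study the defocusing Schr\"odinger and wave equations with an arbitrary odd power nonlinearity on the circle and, after Wick ordering, on the two-dimensional torus. At the times of a Poisson process, a heat bath kicks a fixed finite set of Fourier modes. The other modes are neither forced nor damped. We prove that the Gibbs measure is mixing, so that every absolutely continuous initial distribution returns to equilibrium. For the Schr\"odinger equation, two modes suffice on the circle and three on the torus. The kicks may take only finitely many values.}

\section{Introduction}\label{intro}
We consider the following Hamiltonian equations on the torus $\T^d$, $d=1,2$:
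\begin{align}
i\dot u+\Delta u-u&=\kappa|u|^{m-1}u,\label{E:nls}\\
\ddot w-\Delta w+w&=-\kappa w^m.\label{E:nlw}
\end{align}
Here $u$ is complex, $w$ is real, $\kappa>0$, and $m\ge3$ is an odd integer. For $d=2$ the nonlinearities are Wick ordered. Each equation has an invariant Gibbs measure $\mu$. We couple the equation to a heat bath through a finite-dimensional space $E$ of trigonometric polynomials. The solution evolves freely between random times $\tau_1<\tau_2<\dots$, whose gaps are independent and exponentially distributed. At time $\tau_k$ it receives a kick $\eta_k\in E$, chosen by a rule that preserves $\mu$. For instance, one may replace a few Fourier coefficients of $\dot w$ by new Gaussian variables, as in Andersen's thermostat \cite{And}.

Our main result is Theorem \ref{T:main}. It says that this process is mixing if the bath acts on the modes $1,e^{ix_1},\dots,e^{ix_d}$ of $u$, or on the modes $1,\cos x_j,\sin x_j$ of $\dot w$. Thus the law of the solution converges to $\mu$ on every Borel set whenever the initial law is absolutely continuous with respect to $\mu$, and almost every trajectory is equidistributed. There is no restriction on $\kappa$, on $m$ or on the rate of the kicks.

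The statistical mechanics of (\ref{E:nls}) and (\ref{E:nlw}), and with it the problem of relaxation to $\mu$, goes back to \cite{Fr,LRS,MV}. Invariance of $\mu$ was proved in \cite{Fr,MV,Zh,B94} for $d=1$ and in \cite{B96,OT20,DNY} for $d=2$. Without a bath, $\mu$ is not ergodic for (\ref{E:nls}), since the (renormalised) mass is conserved, and its ergodicity for (\ref{E:nlw}) is not known.

Relaxation has been established when the bath acts on \emph{all} the modes. Lebowitz, Mounaix and Wang \cite{LMW} treated truncated Schr\"odinger equations, and Carlen, Fr\"ohlich and Lebowitz \cite{CFL} the untruncated focusing equation on the circle. Tolomeo \cite{T20,T23} proved ergodicity of the Gibbs measure for wave equations with damping and space-time white noise in dimensions one and two. Baths acting on a few degrees of freedom are well understood for many finite chains of oscillators; see, e.g., \cite{EPR}. The work closest to our setting is that of Rey-Bellet and Thomas \cite{RT}. They coupled the cubic wave equation on the circle to heat baths by an operator of finite rank, constructed the dynamics, and showed that the Gibbs measure is invariant at equal temperatures. To our knowledge, it has remained open whether a bath of finite rank can thermalise (\ref{E:nls}) or (\ref{E:nlw}), even for $d=1$ and $m=3$.

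There are many mixing results for PDE's with finite-dimensional noise, such as \cite{HM,Ner} for parabolic equations and \cite{DO,CXZ,LLS} for Schr\"odinger equations. They rely on a dissipation that acts on infinitely many modes and contracts the high frequencies. In our problem there is no such contraction. Moreover, typical solutions have infinite energy, and for $d=2$ they are only distributions.

From Nersesyan's paper \cite{Ner} on the Ginzburg--Landau equation we take the idea of randomising the times of the kicks. That paper, like ours, deduces mixing from the fact that finitely many modes are determining. In \cite{Ner} the latter fact is a Foia\c{s}--Prodi estimate, and the arbitrarily short gaps between kicks are a difficulty to be overcome. Here no such estimate is available, and it is the short gaps that make the kicked modes determining. The proof has three parts.
\begin{enumerate}
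\item[(i)] Since the gaps are random, an observable that survives in the limit $t\to\infty$ is insensitive to a kick applied at \emph{any} moment of the free evolution.
\item[(ii)] Such an observable is invariant under a map $T$ composed of kicks and of the free flow over times $\pm\de$. The kicks are arranged so as to take a finite difference of the nonlinearity. Then $Tu$ is close to $u+\de g$, where $g$ is a new direction, for example $i|e|^{m-1}e$ with $e\in E$.
\item[(iii)] The observable is only measurable, so one must also show that $T$ changes the energy as the translation by $\de g$ does, up to $o(\de)$.
\end{enumerate}
Part (iii) is the main difficulty. For (\ref{E:nls}) with $d=2$, the change of energy contains terms which are individually much larger than $\de$. The largest ones cancel exactly, because the flow runs back and forth over the same time interval. The next ones are of the form $\de Y$, where the direct bound for $Y$ diverges as $\de\to0$. We prove that $Y\to0$ by using $Y$ itself as a test function in the change of variables formula for $T$. No estimate on the flow is used other than the invariance of $\mu$.

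Several ingredients are classical. Part (i) is a form of the theorem that completely non-unitary contractions tend weakly to zero \cite{Fog}. Separating the invariance under the noise from the invariance under the flow, and then taking commutators, is familiar from infinite particle systems with noise in the bulk \cite{FFL,LO}. The algebra that generates new modes is that of Agrachev and Sarychev \cite{AS,Sar}. Return to equilibrium is understood as in Jak\v{s}i\'c and Pillet \cite{JP}. We make no claim about initial laws that are singular with respect to $\mu$, and we do not treat the diffusive baths of \cite{RT}.

Sections \ref{S:pre} and \ref{S:MP} describe the flow and the Markov process. In Section \ref{S:MR} we reduce Theorem \ref{T:main} to Proposition \ref{P:A}, a statement about the deterministic flow. That proposition is proved in Sections \ref{S:CO} and \ref{S:PP}. Standard Gaussian estimates are collected in the Appendix.

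\bigskip
\textbf{Notation}

\medskip\noindent
The torus $\T^d=(\R/2\pi\Z)^d$ carries the normalised Lebesgue measure. We set $(u,v)=\Re\int u\bar v\,\dd x$, $\|u\|^2=(u,u)$, $A=1-\Delta$ and $\langle k\rangle=(1+|k|^2)^{1/2}$. Gradients of functionals are taken with respect to $(\cdot,\cdot)$.
\\ $X=H^{-1}(\T^d;\C)$ is the phase space.
\\ $\TT$ is the space of complex trigonometric polynomials. Subspaces and spans are real unless stated otherwise.
\\ $\Pi_N$, $N\ge3$, is the projection onto the modes $e^{ik\cdot x}$ with $|k|\le N$.
\\ $L_h$, $h\in\TT$, is the translation $u\mapsto u+h$, and $\partial_h$ is the derivative along $h$.
\\ A \emph{test function} is a bounded smooth function of finitely many Fourier coefficients whose gradient grows at most polynomially.
\\ Identities between measurable functions on $X$ hold almost everywhere. The letter $C$ stands for positive constants whose values do not matter.

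\section{Preliminaries}\label{S:pre}
We write both equations in the form
\begin{equation}\label{E:eq}
\dot u=J\big(Au+F(u)\big).
\end{equation}
For (\ref{E:nls}) we take $J=-i$ and $P(z)=\frac{\kappa}{m+1}|z|^{m+1}$. For (\ref{E:nlw}) we take
$$
u=w+iA^{-1/2}\dot w,\qquad J=-iA^{-1/2},\qquad P(z)=\tfrac{\kappa}{m+1}(\Re z)^{m+1}.
$$
Formally $F(u)=\nabla P(u)$, where $\C$ is identified with $\R^2$. The precise definition follows.

Let $\gamma$ be the law on $X$ of $\sum_k\langle k\rangle^{-1}\xi_ke^{ik\cdot x}$, where $\Re\xi_k,\Im\xi_k$ are independent standard Gaussian variables. The linear group $S_t=e^{tJA}$ multiplies each Fourier coefficient by a number of modulus one. Hence it preserves $\gamma$ and $\|\cdot\|$. The operators $S_t$, $J$ and $\Pi_N$ commute, and $\|Ju\|\le\|u\|$.

Set $P_N=P$ for $d=1$. For $d=2$, let $P_N$ be the Wick ordered polynomial
$$
P_N=\exp\big(-\tfrac12\sigma_N\Delta_z\big)P,\qquad \sigma_N=\sum_{|k|\le N}\langle k\rangle^{-2}\le C\log N .
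$$
In both cases we define
$$
V_N(u)=\int P_N(\Pi_Nu)\,\dd x,\qquad F_N(u)=\nabla V_N(u)=\Pi_N\big(\nabla P_N(\Pi_Nu)\big),
$$
and $\Lambda_N(u)=\log N+\|\Pi_Nu\|_{L^\infty}$. The first and second derivatives of $P_N$ are bounded by $C(\log N+|z|)^m$. Therefore
\begin{align}
\|F_N(u)\|&\le C\Lambda_N(u)^m,\label{E:F0}\\
\|F_N(u)-F_N(v)\|&\le C\big(\Lambda_N(u)+\Lambda_N(v)\big)^m\|\Pi_N(u-v)\|,\label{E:F1}\\
|V_N(v)-V_N(u)-(F_N(u),v-u)|&\le C\big(\Lambda_N(u)+\Lambda_N(v)\big)^m\|\Pi_N(u-v)\|^2.\label{E:F2}
\end{align}
The next two lemmas are standard (see \cite{Sim,OT18}); we recall their proofs in the Appendix.

\begin{lemma}\label{L:G}
There are measurable maps $V:X\to\R$ and $F:X\to X$ such that, for all $p<\infty$ and $\e>0$,
\begin{align}
\|V-V_N\|_{L^p(\gamma)}+\|F-F_N\|_{L^p(\gamma;X)}&\le C_pN^{-1/2},\label{E:G1}\\
\|\Lambda_N\|_{L^p(\gamma)}+\|\Pi_NF\|_{L^p(\gamma;L^2)}&\le C_{p,\e}N^\e.\label{E:G2}
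\end{align}
\end{lemma}

The energy $\frac12(Au,u)+V(u)$ is infinite almost everywhere, but its increment under a translation by $h\in\TT$ is finite:
$$
W_h(u)=(Au,h)+\tfrac12(Ah,h)+V(u+h)-V(u).
$$
The Gibbs measure is the probability measure $\mu=\textup{const}\cdot e^{-V}\gamma$. It is equivalent to~$\gamma$.

\begin{lemma}\label{L:N}
For every $p<\infty$, we have $e^{-V}\in L^p(\gamma)$ and $e^{|W_h|}\in L^p(\mu)$. The norm of $e^{|W_h|}$ is bounded when $h$ varies in a bounded subset of a finite-dimensional subspace of $\TT$.
\end{lemma}

By the Cameron--Martin formula,
\begin{equation}\label{E:CM}
\int\varphi(u+h)e^{-W_h(u)}\mu(\dd u)=\int\varphi\,\dd\mu,\qquad\varphi\in L^1(\mu).
\end{equation}
We use the following known theorem as a black box.

\begin{theorem}\label{T:flow}
There is a measurable map $(t,u)\mapsto\Phi_t(u)$ from $\R\times X$ to $X$ such that every $\Phi_t$ preserves $\mu$ and, for all $t,s\in\R$ and $\mu$-a.e. $u$, we have $\Phi_{t+s}(u)=\Phi_t(\Phi_s(u))$ and
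\begin{equation}\label{E:Du}
\Phi_t(u)=S_tu+\int_0^tS_{t-\theta}JF(\Phi_\theta(u))\,\dd\theta .
\end{equation}
\end{theorem}

For (\ref{E:nls}) this is due to Bourgain when $d=1$ \cite{B94} or $d=2$, $m=3$ \cite{B96}, and to Deng, Nahmod and Yue when $d=2$ and $m$ is arbitrary \cite{DNY}. For (\ref{E:nlw}), see \cite{Fr,MV,Zh} when $d=1$ and Oh and Thomann \cite{OT20} when $d=2$. Normalisations vary between these papers. The term $-u$ in (\ref{E:nls}) is removed by the substitution $u\mapsto e^{it}u$, which preserves $\mu$. A change of temperature amounts to a change of $\kappa>0$, whose value plays no role in the proofs.

We shall often transport estimates along these maps. Let the vectors $h$ below belong to a bounded subset of a finite-dimensional subspace of $\TT$, and let $\Psi$ be a composition of at most $n$ maps of the form $\Phi_t$ or $L_h$. The Cameron--Martin formula, Lemma \ref{L:N} and the Cauchy--Schwarz inequality give
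\begin{equation}\label{E:tr}
\|G\circ\Psi\|_{L^p(\mu)}\le C\|G\|_{L^{2^np}(\mu)},\qquad
\|G\circ L_h\circ S_t\|_{L^p(\mu)}\le C\|G\|_{L^{4p}(\gamma)},
\end{equation}
where $C$ does not depend on $G$ or on the times involved. In particular, composition with these maps respects equality almost everywhere.

Finally, we need a criterion for translation invariance, also proved in the Appendix.

\begin{lemma}\label{L:W}
Let $f\in L^\infty(\mu)$ and $g\in\TT$. Suppose that
\begin{equation}\label{E:weak}
\int f\,\big(\partial_g\varphi-(Au+F(u),g)\,\varphi\big)\,\dd\mu=0
\end{equation}
for every test function $\varphi$. Then $f\circ L_{sg}=f$ for all $s\in\R$.
\end{lemma}

\section{The Markov process associated with the kicked equation}\label{S:MP}
Let $E\subset\TT$ be a finite-dimensional subspace. The bath is described by a Markov kernel $Q$ on $X$ that preserves $\mu$ and satisfies $Q(u,u+E)=1$. Let $\tau_0=0$, and let the gaps $t_k=\tau_k-\tau_{k-1}$ be independent exponential variables with parameter $\la>0$, independent of $u_0$. We set
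$$
u_t=\Phi_{t-\tau_k}(u_{\tau_k})\quad\text{for }\tau_k<t<\tau_{k+1},\qquad
u_{\tau_k}=\Phi_{t_k}(u_{\tau_{k-1}})+\eta_k,
$$
where, given the times and the earlier states, $u_{\tau_k}$ has the law $Q(\Phi_{t_k}(u_{\tau_{k-1}}),\cdot)$. If the law of $u_0$ is absolutely continuous with respect to $\mu$, then so are the laws of all these states. Hence the null sets in Theorem \ref{T:flow} are never met. If $u_0$ has the law $\mu$, the process is stationary.

The operators $U_tf=f\circ\Phi_t$ form a measurable, hence strongly continuous, group of isometries of the real space $L^2(\mu)$. Let $K$ be its skew-adjoint generator. Conditioning on the times of the kicks, we see that $\PPPP_tf(u)=\E_uf(u_t)$ is given by
$$
\PPPP_t=e^{-\la t}\sum_{k\ge0}\la^k\int_{t_1+\dots+t_k\le t}U_{t_1}Q\cdots U_{t_k}Q\,U_{t-t_1-\dots-t_k}\,\dd t_1\cdots\dd t_k ,
$$
where all $t_j\ge0$. Thus $\PPPP_t$ is the contraction semigroup generated by $K+\la(Q-I)$. Introduce the bounded non-negative quadratic form
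$$
\DD(f)=\int(f-Qf)f\,\dd\mu=\frac12\iint\big(f(v)-f(u)\big)^2Q(u,\dd v)\mu(\dd u).
$$
By Jensen's inequality, $\|Qf-f\|_{L^2(\mu)}^2\le2\DD(f)$.

\begin{lemma}\label{L:lim}
Let $f\in L^2(\mu)$, and suppose that $\PPPP_{r_n}f\to f_*$ weakly in $L^2(\mu)$ for a sequence $r_n\to\infty$. Then $\DD(U_sf_*)=0$ for every $s\in\R$.
\end{lemma}
\begin{proof}
Write $f_t=\PPPP_tf$. If $f$ is in the domain of $K$, then $\frac{\dd}{\dd t}\|f_t\|_{L^2(\mu)}^2=-2\la\DD(f_t)$. By density, for every $f\in L^2(\mu)$,
\begin{equation}\label{E:dis}
2\la\int_0^\infty\DD(f_t)\,\dd t\le\|f\|_{L^2(\mu)}^2 .
\end{equation}
As $U_s$ is a group, Duhamel's formula
$$
f_{t+s}=U_sf_t+\la\int_0^sU_{s-\theta}(Q-I)f_{t+\theta}\,\dd\theta
$$
holds for all $s\ge-t$. For fixed $s$, the integral tends to zero in $L^2(\mu)$ as $t\to\infty$, by (\ref{E:dis}). Hence $f_{r_n+s}\to U_sf_*$ weakly for every $s\in\R$. The form $\DD$ is weakly lower semicontinuous, so Fatou's lemma and (\ref{E:dis}) give
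$$
\int_{-R}^R\DD(U_sf_*)\,\dd s\le\liminf_{n\to\infty}\int_{r_n-R}^{r_n+R}\DD(f_t)\,\dd t=0
$$
for every $R>0$. It remains to note that $s\mapsto\DD(U_sf_*)$ is continuous.
\end{proof}

\section{Main result}\label{S:MR}
We impose the following condition on the bath.

\begin{condition}\label{C:1}
\begin{enumerate}
\item[(i)] For (\ref{E:nls}), $E$ is the complex span of $e^{ik\cdot x}$, $k\in\KK$, where $\KK\subset\Z^d$ is a finite set whose differences generate the group $\Z^d$. For (\ref{E:nlw}), $E=iA^{-1/2}G_0$, where $G_0$ is the span of $1,\cos x_j,\sin x_j$, $1\le j\le d$; in other words, a kick adds an element of $G_0$ to $\dot w$.
\item[(ii)] There is a probability measure $\ell$ on $E$, not concentrated on a proper subspace, and a measurable function $\alpha>0$ on $X\times E$ such that, for $\mu$-a.e. $u$,
$$
Q(u,\Gamma)\ge\int_EI_\Gamma(u+e)\,\alpha(u,e)\,\ell(\dd e)\qquad\text{for all Borel sets }\Gamma\subset X.
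$$
\end{enumerate}
\end{condition}

Here are two kernels that preserve $\mu$ and satisfy (ii). The first resamples the $E$-component of $u$ from its conditional distribution under $\mu$, given the other components. For (\ref{E:nlw}) this is Andersen's thermostat. The second is the Metropolis rule: a kick $e$ is drawn from a symmetric law $\ell$ and accepted with probability $\min(1,e^{-W_e(u)})$. This kernel is reversible by (\ref{E:CM}). One may take $\ell$ to be uniform on the vectors of a basis of $E$ and their opposites.

\begin{theorem}\label{T:main}
Let $d\in\{1,2\}$, let $m\ge3$ be odd, and let $\kappa,\la>0$. Under Condition \ref{C:1}, the following assertions hold for both (\ref{E:nls}) and (\ref{E:nlw}).
\begin{enumerate}
\item[(i)] For all $f,f'\in L^2(\mu)$,
\begin{equation}\label{E:mix}
\int f'\,\PPPP_tf\,\dd\mu\to\int f'\,\dd\mu\int f\,\dd\mu\qquad\text{as }t\to\infty.
\end{equation}
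\item[(ii)] If the law of $u_0$ is absolutely continuous with respect to $\mu$, then
$$
\pP\{u_t\in\Gamma\}\to\mu(\Gamma)\qquad\text{for every Borel set }\Gamma\subset X.
$$
In particular, $\mu$ is the only absolutely continuous stationary measure.
\item[(iii)] For every $f\in L^1(\mu)$ and $\mu$-a.e. initial point, $t^{-1}\int_0^tf(u_s)\,\dd s\to\int f\,\dd\mu$ almost surely.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1.} We first reduce the theorem to (i). Assertion (ii) follows from (\ref{E:mix}) by taking $f=I_\Gamma$ and approximating the density of the initial law in $L^1(\mu)$ by bounded functions. For the stationary process, the time averages in (iii) converge almost surely and in $L^1$ by Birkhoff's theorem. If $f$ is bounded, their variance tends to zero by (\ref{E:mix}), so the limit is $\int f\,\dd\mu$. The general case follows by approximation in $L^1(\mu)$.

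The family $\PPPP_tf$ is bounded in $L^2(\mu)$ and has constant mean. Hence, to prove (i), it is enough to show that each of its weak limit points $f_*$ as $t\to\infty$ is constant.

\textbf{Step 2.} We use the following property of the deterministic flow.

\begin{proposition}\label{P:A}
Let $E$ be as in Condition \ref{C:1}, and let $B\subset E$ be a set that spans $E$. If $f\in L^2(\mu)$ satisfies
\begin{equation}\label{E:inv}
(U_tf)\circ L_e=U_tf\qquad\text{for all }t\in\R,\ e\in B,
\end{equation}
then $f$ is constant.
\end{proposition}

By Lemma \ref{L:lim} and Condition \ref{C:1}, for every $t\in\R$,
$$
\iint\big(U_tf_*(u+e)-U_tf_*(u)\big)^2\alpha(u,e)\,\mu(\dd u)\ell(\dd e)=0 .
$$
Hence there is a set $B\subset E$ with $\ell(B)=1$ such that $f_*$ satisfies (\ref{E:inv}) for rational $t$. The relation extends to all $t$, because $t\mapsto U_tf_*$ is continuous in $L^2(\mu)$ and, by (\ref{E:tr}), composition with $L_e$ is continuous from $L^2(\mu)$ to $L^1(\mu)$. As $\ell$ is not concentrated on a proper subspace, $B$ spans $E$. By Proposition \ref{P:A}, $f_*$ is constant.
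\end{proof}

\begin{remark}
For (\ref{E:nls}) on the circle, the theorem applies to $\KK=\{0,1\}$, and one mode $\KK=\{k_0\}$ is not enough. Indeed, the quantities
$$
M_N(u)=\sum_{|k|\le N}(k-k_0)|\hat u(k)|^2
$$
converge in $L^2(\gamma)$ to a non-constant function $M$ that does not depend on $\hat u(k_0)$. The flow of (\ref{E:eq}) with $F_N$ in place of $F$ preserves both $M_N$ and $e^{-V_N}\gamma$, and converges to $\Phi_t$ in measure \cite{B94}. Passing to the limit, we see that $M$ is conserved by the kicked process.
\end{remark}

\begin{remark}
In general, the convergence (\ref{E:mix}) has no uniform rate. Consider (\ref{E:nlw}) and put $f_k(u)=\langle k\rangle|\hat u(k)|$. For large $|k|$ we have $Qf_k=f_k$. By (\ref{E:Du}),
$$
\|U_tf_k-f_k\|_{L^2(\mu)}\le|t|\,\e_k,\qquad\e_k=\|\hat F(k)\|_{L^2(\mu)} .
$$
Hence $\|Kf_k\|_{L^2(\mu)}\le\e_k$ and $\|\PPPP_tf_k-f_k\|_{L^2(\mu)}\le t\e_k$. Under $\gamma$, the covariance function of $F$ is a polynomial in the Green function of $A$, and is therefore integrable. The Riemann--Lebesgue lemma and hypercontractivity give $\e_k\to0$. The variance of $f_k$ under $\mu$ tends to that of $|\xi_0|$, which is positive. So the norm of $\PPPP_t$ on functions of mean zero equals one for every $t$.
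\end{remark}

\section{Commutators of the kicks and the flow}\label{S:CO}
Throughout this section we fix $e,h\in\TT$ and an integer $l\ge1$ such that
\begin{equation}\label{E:top}
\frac{\partial^l}{\partial a^l}\big(aAe+F_N(u+ae)\big)=h\qquad\text{for all }a\in\R,\ u\in X\text{ and large }N,
\end{equation}
and we set $g=Jh$. Our aim is to produce the translations along $g$ from the flow and from the translations by integer multiples of $e$.

For a polynomial $p$ of degree at most $l$, we have $\sum_{a=0}^l(-1)^{l-a}\binom lap(a)=p^{(l)}$. Counted with multiplicity, this sum has $2^{l-1}$ terms of each sign. Listing them with alternating signs, we obtain integers $a_1,\dots,a_q$, $q=2^l$, such that
$$
\sum_{j=1}^qs_jp(a_j)=p^{(l)},\qquad s_j=(-1)^{j-1}.
$$
In particular, by (\ref{E:top}),
\begin{equation}\label{E:can}
\sum_{j=1}^qs_j=0,\qquad\sum_{j=1}^qs_j\big(a_jAe+F_N(u+a_je)\big)=h .
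\end{equation}
Let $\Phi_t^a=L_{-ae}\circ\Phi_t\circ L_{ae}$. For small $\de>0$, we define the following functions of $u\in X$:
\begin{equation}\label{E:T}
u^0=u,\qquad u^j=\Phi^{a_j}_{s_j\de}(u^{j-1}),\qquad T_\de u=u^q .
\end{equation}
We compare $u^j$ with the linear evolution $z^j=S_{\theta_j}u$, where $\theta_j=\de$ for odd $j$ and $\theta_j=0$ for even $j$.

For a function $G$ of $u$ that depends on $\de$ and takes values in $\R$ or in $L^2(\T^d)$, we write $G=O_*(\de^\beta)$ if its norm in $L^p(\mu)$ is at most $C_{p,\e}\de^{\beta-\e}$ for all $p<\infty$, $\e>0$ and small $\de$. If $G$ also depends on $\theta\in[0,\de]$, the bound is required to be uniform in $\theta$. By H\"older's inequality, the exponents add under multiplication.

A \emph{cut-off} is a number $N=\de^{-b}$ with $b>0$ fixed. If $N$ is a cut-off, so is
$$
N'=(N/\de)^2.
$$
We take $\de$ so small that $\Pi_N$ fixes $e$ and $h$, and that (\ref{E:top}) holds for $N$ and $N'$. By (\ref{E:tr}), the estimates of Lemma \ref{L:G} remain valid in $L^p(\mu)$ when the argument $u$ is replaced by any of the points that appear below. In particular, $\Lambda_N$ and $\Pi_NF$ are $O_*(1)$ at these points for every cut-off $N$.

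\begin{lemma}\label{L:1}
Let $N$ be a cut-off, and for $0\le j\le q$ set
$$
\rho_j(u)=\frac1\de\sum_{i=1}^js_i\int_0^\de\Pi_NS_{\theta_j-\theta}J\big(a_iAe+F_{N'}(S_\theta u+a_ie)\big)\,\dd\theta .
$$
Then $\rho_j=O_*(1)$, and
\begin{align}
\Pi_N(u^j-z^j)&=\de\rho_j(u)+O_*(\de^2),\label{E:d1}\\
\Pi_N(T_\de u-u-\de g)&=O_*(\de^2).\label{E:d2}
\end{align}
\end{lemma}
\begin{proof}
The bound on $\rho_j$ follows from (\ref{E:F0}). For $\theta\in[0,\de]$, let
$$
v_j(\theta)=\Phi^{a_j}_{\theta-\theta_{j-1}}(u^{j-1}),
$$
so that $v_j(\theta_{j-1})=u^{j-1}$ and $v_j(\theta_j)=u^j$. Formula (\ref{E:Du}) gives
\begin{equation}\label{E:leg}
S_{-\theta}v_j(\theta)=S_{-\theta_{j-1}}u^{j-1}+\int_{\theta_{j-1}}^\theta S_{-t}J\big(a_jAe+F(v_j(t)+a_je)\big)\,\dd t .
\end{equation}
Apply $\Pi_{N'}$ and use (\ref{E:G2}). By induction on $j$, we obtain
\begin{equation}\label{E:d0}
\Pi_{N'}\big(v_j(\theta)-S_\theta u\big)=O_*(\de).
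\end{equation}
Next, $\|\Pi_N(F-F_{N'})\|\le CN\|F-F_{N'}\|_X$ and $N(N')^{-1/2}=\de$. Using first (\ref{E:G1}), and then (\ref{E:F1}) and (\ref{E:d0}), we find
\begin{align*}
\Pi_NF(v_j(\theta)+a_je)&=\Pi_NF_{N'}(v_j(\theta)+a_je)+O_*(\de)\\
&=\Pi_NF_{N'}(S_\theta u+a_je)+O_*(\de).
\end{align*}
Substitute this into (\ref{E:leg}) with $\theta=\theta_j$, and note that $\int_{\theta_{j-1}}^{\theta_j}=s_j\int_0^\de$. Summation in $j$ yields (\ref{E:d1}).

For $j=q$ we have $z^q=u$, and (\ref{E:can}) applies under the integral sign for each $\theta$. Thus $\rho_q=\de^{-1}\int_0^\de S_{-\theta}g\,\dd\theta=g+O(\de)$, which proves (\ref{E:d2}).
\end{proof}

We now examine how $T_\de$ transforms $\mu$. Since $W_{-ae}(v+ae)=-W_{ae}(v)$, repeated use of (\ref{E:CM}) and of the invariance of $\mu$ under $\Phi_t$ gives
\begin{equation}\label{E:CV}
\int\varphi(T_\de u)e^{-D(u)}\mu(\dd u)=\int\varphi\,\dd\mu,\qquad\varphi\in L^1(\mu),
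\end{equation}
where
$$
D(u)=\sum_{j=1}^q\big(W_{a_je}(u^{j-1})-W_{a_je}(u^j)\big)
$$
is the total work done by the kicks. By Lemma \ref{L:N} and (\ref{E:tr}), both $e^{|D|}$ and $e^{|W_{\de g}|}$ are $O_*(1)$.

\begin{lemma}\label{L:2}
As $\de\to0$,
$$
\big\|e^{-D}-1+\de\,(Au+F(u),g)\big\|_{L^2(\mu)}=o(\de).
$$
\end{lemma}
\begin{proof}
\textbf{Step 1.} We expand $D$ to first order. Take $N=\de^{-4}$. Let $w_j$ be the function obtained from $W_{a_je}$ by replacing $V$ with $V_N$. It depends only on $\Pi_Nu$, and
$$
\nabla w_j(u)=a_jAe+F_N(u+a_je)-F_N(u).
$$
For $i\in\{j-1,j\}$, estimates (\ref{E:G1}), (\ref{E:F2}) and (\ref{E:d1}) give
$$
W_{a_je}(u^i)=w_j(u^i)+O_*(\de^2)=w_j(z^i)+\de\big(\nabla w_j(z^i),\rho_i(u)\big)+O_*(\de^2).
$$
By (\ref{E:can}), the function $\sum_js_jw_j$ has the constant gradient $h$. Since the points $z^j$ alternate between $u$ and $S_\de u$, we obtain the exact identity
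$$
\sum_{j=1}^q\big(w_j(z^{j-1})-w_j(z^j)\big)=\sum_{j=1}^qs_j\big(w_j(u)-w_j(S_\de u)\big)=(h,u-S_\de u).
$$
Consequently $D=\de Z+O_*(\de^2)$, where
$$
Z(u)=\Big(\frac{h-S_{-\de}h}{\de},u\Big)+\sum_{j=1}^q\Big[\big(\nabla w_j(z^{j-1}),\rho_{j-1}(u)\big)-\big(\nabla w_j(z^j),\rho_j(u)\big)\Big].
$$
In the same way, (\ref{E:G1}) and (\ref{E:F2}) give $W_{\de g}=\de Z'+O_*(\de^2)$, where
$$
Z'(u)=(Au+F_N(u),g).
$$
Both $Z$ and $Z'$ are $O_*(1)$. As $|e^{-y}-1+y|\le y^2e^{|y|}$, it follows that
\begin{equation}\label{E:exp}
e^{-D}=1-\de Z+O_*(\de^2),\qquad e^{-W_{\de g}}=1-\de Z'+O_*(\de^2).
\end{equation}
By (\ref{E:G1}), $Z'\to(Au+F(u),g)$ in $L^2(\mu)$. It remains to prove that $Y=Z-Z'$ tends to zero in $L^2(\mu)$.

\textbf{Step 2.} We estimate the increments of $Y$. Put
$$
\Xi(u)=\Lambda_N(u)^m+\Lambda_N(S_\de u)^m+\frac1\de\int_0^\de\Lambda_{N'}(S_\theta u)^m\,\dd\theta .
$$
Let $G(u)$ be any of the functions $F_N(u)$, $\nabla w_j(z^i)$, $\rho_j(u)$. By (\ref{E:F0}) and (\ref{E:F1}),
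$$
\|G(u)\|\le C\Xi(u),\qquad\|G(u)-G(v)\|\le C\big(\Xi(u)+\Xi(v)\big)\|\Pi_{N'}(u-v)\| .
$$
The linear terms of $Z$ and $Z'$ are scalar products of $\Pi_Nu$ with vectors that are bounded uniformly in $\de$. Therefore, for all $u,v\in X$,
$$
|Y(u)|\le C\Xi(u)^2,\qquad|Y(u)-Y(v)|\le C\big(\Xi(u)+\Xi(v)\big)^2\|\Pi_{N'}(u-v)\| .
$$
By (\ref{E:G2}) and (\ref{E:tr}), the functions $\Xi(u)$, $\Xi(u+\de g)$ and $\Xi(T_\de u)$ are $O_*(1)$. Applying (\ref{E:d2}) with the cut-off $N'$ in place of $N$, we get
\begin{equation}\label{E:Y}
Y(T_\de u)-Y(u+\de g)=O_*(\de^2),\qquad Y(u+\de g)-Y(u)=O_*(\de).
\end{equation}

\textbf{Step 3.} Take $\varphi=Y$ in (\ref{E:CV}), and also in (\ref{E:CM}) for the translation by $\de g$. The right-hand sides coincide, so
$$
0=\int\big(Y(T_\de u)-Y(u+\de g)\big)e^{-D}\dd\mu+\int Y(u+\de g)\big(e^{-D}-e^{-W_{\de g}}\big)\dd\mu .
$$
The first integrand is $O_*(\de^2)$ by (\ref{E:Y}). The second equals $-\de Y^2+O_*(\de^2)$ by (\ref{E:exp}) and (\ref{E:Y}). Hence
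$$
\int Y^2\,\dd\mu\le C_\e\de^{1-\e}\qquad\text{for every }\e>0,
$$
and the lemma is proved.
\end{proof}

\begin{lemma}\label{L:3}
Suppose that $f\in L^\infty(\mu)$ satisfies $(U_tf)\circ L_e=U_tf$ for all $t\in\R$. Then $f\circ L_{sg}=f$ for all $s\in\R$.
\end{lemma}
\begin{proof}
Each function $U_tf$ is invariant under $L_{ae}$ for $a\in\Z$. Hence
$$
(U_tf)\circ\Phi_\theta^a=U_{t+\theta}f\qquad\text{for }a\in\Z,\ t,\theta\in\R .
$$
The times $s_j\de$ in (\ref{E:T}) add up to zero, so $f\circ T_\de=f$. Let $\varphi$ be a test function. Applying (\ref{E:CV}) to $f\varphi$, we obtain
\begin{equation}\label{E:last}
\int f\,\big(\varphi(T_\de u)e^{-D}-\varphi(u)\big)\,\dd\mu=0 .
\end{equation}
By (\ref{E:d2}), $\varphi(T_\de u)=\varphi(u+\de g)+O_*(\de^2)$. By dominated convergence, this equals $\varphi+\de\,\partial_g\varphi+o(\de)$ in $L^2(\mu)$. Divide (\ref{E:last}) by $\de$ and let $\de\to0$. In view of Lemma \ref{L:2}, we arrive at (\ref{E:weak}), and Lemma \ref{L:W} applies.
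\end{proof}

\section{Proof of Proposition \ref{P:A}}\label{S:PP}
Let $\aA$ be the set of functions $f\in L^\infty(\mu)$ that satisfy (\ref{E:inv}). Replacing $f$ by $\arctan f$, we see that it suffices to prove that $\aA$ consists of constants. Note that $U_t\aA=\aA$ for all $t$. Define
$$
\GG=\{e\in\TT:\ f\circ L_e=f\text{ for all }f\in\aA\},\qquad\EE=\{e\in\TT:\ \R e\subset\GG\}.
$$
Then $\GG$ is an additive group containing $B$, and $\EE$ is a vector space. Lemma \ref{L:3} says that
\begin{equation}\label{E:rule}
\text{if }e\in\GG\text{ and (\ref{E:top}) holds, then }Jh\in\EE .
\end{equation}
We claim that $\EE=\TT$.

\textbf{Step 1: the Schr\"odinger equation.} Relation (\ref{E:top}) holds for every $e\in\TT$, with $l=m$ and $h=m!\,\kappa|e|^{m-1}e$. So the real polynomial map $R(e)=i|e|^{m-1}e$ sends $\GG$ into $\EE$. Let $G$ be the span of $\GG$; it contains both $E$ and $\EE$. A polynomial with values in $\TT/\EE$ that vanishes on $\Z^n$ vanishes on $\R^n$. Hence
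\begin{equation}\label{E:RG}
R(G)\subset\EE\subset G .
\end{equation}
Since $R(ie)=iR(e)$, the complex subspace $G'=G\cap iG$ is stable under $e\mapsto|e|^{m-1}e$. It contains $E$.

Write $m=2r+1$ and take $e=\zeta_1g_1+\dots+\zeta_mg_m$, where $g_j\in G'$ and $\zeta_j\in\C$. Then $|e|^{m-1}e$ is a polynomial in $\zeta,\bar\zeta$ with values in $G'$, so its coefficients belong to $G'$. The coefficient of $\zeta_1\cdots\zeta_{r+1}\bar\zeta_{r+2}\cdots\bar\zeta_m$ shows that
$$
g_1\cdots g_{r+1}\,\bar g_{r+2}\cdots\bar g_m\in G'.
$$
Taking exponentials for the $g_j$, we see that the set $\{k:e^{ik\cdot x}\in G'\}$ is stable under $(k_1,k_2,k_3)\mapsto k_1+k_2-k_3$. This set contains $\KK$, and the differences of elements of $\KK$ generate $\Z^d$. Hence it equals $\Z^d$, and $G=\TT$. Finally, $R(\zeta e^{ik\cdot x})=i|\zeta|^{m-1}\zeta e^{ik\cdot x}$, so (\ref{E:RG}) gives $\EE=\TT$.

\textbf{Step 2: the wave equation.} Let $v$ be a real trigonometric polynomial. As $F_N(u)$ depends only on $\Re u$, relation (\ref{E:top}) holds for $e=iA^{-1/2}v$ with $l=1$ and $h=iA^{1/2}v$. It also holds for $e=v$ with $l=m$ and $h=m!\,\kappa v^m$. Thus (\ref{E:rule}) gives
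\begin{equation}\label{E:two}
iA^{-1/2}v\in\GG\ \Longrightarrow\ v\in\EE,\qquad\qquad v\in\GG\ \Longrightarrow\ iA^{-1/2}(v^m)\in\EE .
\end{equation}
Let $G$ be the space of real-valued elements of $\EE$. The first implication, applied to the elements of $B$, shows that $G_0\subset G$. The two implications together show that $v^m\in G$ for $v\in G$. By polarisation, $G$ contains every product of $m$ of its elements. Since $1\in G$, it is an algebra, and therefore it contains all real trigonometric polynomials.

Every real trigonometric polynomial $v$ is a linear combination of the functions $(1+sv)^m$, $s\in\R$. The second implication in (\ref{E:two}) now gives $iA^{-1/2}v\in\EE$. Hence $\EE=\TT$.

\textbf{Step 3.} Let $f\in\aA$. We have proved that $f\circ L_e=f$ almost everywhere for each $e\in\TT$. By Fubini's theorem, for every $N$ the function $f$ agrees $\gamma$-a.e. with a function of the coefficients $\hat u(k)$, $|k|>N$. These coefficients are independent under $\gamma$. By Kolmogorov's zero--one law, $f$ is constant $\gamma$-a.e., and hence $\mu$-a.e.\qed

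\section{Appendix}
\subsection{Proof of Lemma \ref{L:G}}
For $n\ge2$, consider the sum
$$
\Sigma_n(N)=\sum_{\substack{k_1+\dots+k_n=0\\ \max_j|k_j|>N}}\ \prod_{j=1}^n\langle k_j\rangle^{-2}.
$$
If $|k_1|\ge|k_2|\ge\dots\ge|k_n|$, then $|k_2|\ge|k_1|/n$, and $k_2$ is determined by the other indices. Hence
$$
\Sigma_n(N)\le C\sum_{|k|>N}\langle k\rangle^{-4}(\log\langle k\rangle)^{n-2}\le CN^{-1}.
$$
Let $d=2$ and $M>N$. By the orthogonality of Wick monomials,
$$
\|V_M-V_N\|_{L^2(\gamma)}^2+\|F_M-F_N\|_{L^2(\gamma;X)}^2\le C\Sigma_{m+1}(N).
$$
For the second term, the last factor $\langle k\rangle^{-2}$ comes from the norm of $X$. For $d=1$ we expand $P$ in Wick powers. The coefficients are polynomials in $\sigma_N$, and $\sigma_M-\sigma_N\le C/N$. So the same quantity is at most $C\sum_{n=2}^{m+1}\Sigma_n(N)+CN^{-2}$. This defines $V$ and $F$ and proves (\ref{E:G1}) for $p=2$. The other values of $p$ follow from the hypercontractive inequality
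\begin{equation}\label{E:hyp}
\|G\|_{L^p(\gamma)}\le(p-1)^{n/2}\|G\|_{L^2(\gamma)},\qquad p\ge2,
\end{equation}
which holds for Gaussian polynomials of degree at most $n$ with values in a Hilbert space, and for their limits.

The Gaussian variable $\Pi_Nu(x)$ has variance at most $C\log N$. Together with Bernstein's inequality $\|\Pi_Nu\|_{L^\infty}\le CN^{d/p}\|\Pi_Nu\|_{L^p}$ for large $p$, this gives the bound for $\Lambda_N$ in (\ref{E:G2}). The bound for $\Pi_NF$ then follows from (\ref{E:F0}), (\ref{E:G1}) and the inequality
$$
\|\Pi_NF\|\le\|F_{N^2}\|+CN\|F-F_{N^2}\|_X .
$$

\subsection{Proof of Lemma \ref{L:N}}
We follow Nelson's argument. Fix $b\in\R$, set $G=V+b(V\circ L_h-V)$, and define $G_N$ in the same way from $V_N$. For large $N$,
$$
G_N(u)=\int\Big(P_N(z)+b\big(P_N(z+h(x))-P_N(z)\big)\Big)\Big|_{z=\Pi_Nu(x)}\dd x .
$$
The integrand is the sum of $P(z)$ and terms of lower degree whose coefficients are bounded by powers of $\log N$. For the wave equation, all these terms depend only on $\Re z$. Young's inequality gives $G_N\ge-C(\log N)^C$.

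By (\ref{E:G1}) and the Cameron--Martin formula, $\|G-G_N\|_{L^2(\gamma)}\le CN^{-1/2}$. Using (\ref{E:hyp}) and Chebyshev's inequality, and optimising in $p$, we obtain
$$
\gamma\{G<-1-C(\log N)^C\}\le\gamma\{|G-G_N|>1\}\le C\exp\big(-cN^{1/(m+1)}\big)
$$
with $c>0$. Hence $e^{-G}\in L^p(\gamma)$ for all $p<\infty$. The case $b=0$ is the first assertion of the lemma. For the second, note that
$$
e^{-bW_h}e^{-V}=e^{-G}\exp\big(-b(Au,h)-\tfrac b2(Ah,h)\big),
$$
and apply the Cauchy--Schwarz inequality with $b=\pm p$. All the constants are uniform for $h$ in a bounded subset of a finite-dimensional subspace of $\TT$.

\subsection{Proof of Lemma \ref{L:W}}
Choose $M$ with $\Pi_Mg=g$, and let $\psi$ be a smooth compactly supported function of $\Pi_Mu$. For $\e>0$, the function $\chi(y)=e^y(1+\e e^y)^{-1}$ is bounded together with its derivative. Take $\varphi=\psi\,\chi(V_N)$ in (\ref{E:weak}) and let $N\to\infty$. Since $\partial_gV_N=(F_N,g)$, estimate (\ref{E:G1}) gives
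$$
\int f\,\Big[\omega(V)\big(\partial_g\psi-(Au,g)\psi\big)+\omega'(V)(F,g)\psi\Big]\dd\gamma=0,
$$
where $\omega(y)=(1+\e e^y)^{-1}$. As $\e\to0$, we have $\omega\to1$ and $\omega'\to0$ pointwise, and both functions are bounded by one. Hence
\begin{equation}\label{E:ga}
\int f\,\big(\partial_g\psi-(Au,g)\psi\big)\,\dd\gamma=0 .
\end{equation}
The function $\psi_s(u)=\psi(u+sg)\exp\big(-s(Au,g)-\frac{s^2}2(Ag,g)\big)$ is of the same type as $\psi$, and $\partial_s\psi_s=\partial_g\psi_s-(Au,g)\psi_s$. By (\ref{E:ga}), the integral $\int f\psi_s\,\dd\gamma$ does not depend on $s$. By the Cameron--Martin formula, it equals $\int f(u-sg)\psi(u)\,\gamma(\dd u)$. Since $M$ is arbitrarily large and $\psi$ is arbitrary, $f\circ L_{-sg}=f$ for every $s\in\R$.

\begin{thebibliography}{99}
\bibitem{AS} A. Agrachev, A. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005).
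\bibitem{And} H. C. Andersen, Molecular dynamics simulations at constant pressure and/or temperature, \emph{J. Chem. Phys.} 72 (1980).
\bibitem{B94} J. Bourgain, Periodic nonlinear Schr\"odinger equation and invariant measures, \emph{Comm. Math. Phys.} 166 (1994).
\bibitem{B96} J. Bourgain, Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation, \emph{Comm. Math. Phys.} 176 (1996).
\bibitem{CFL} E. Carlen, J. Fr\"ohlich, J. Lebowitz, Exponential relaxation to equilibrium for a one-dimensional focusing non-linear Schr\"odinger equation with noise, \emph{Comm. Math. Phys.} 342 (2016).
\bibitem{CXZ} Y. Chen, S. Xiang, Z. Zhang, Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise, arXiv:2604.05911.
\bibitem{DO} A. Debussche, C. Odasso, Ergodicity for a weakly damped stochastic non-linear Schr\"odinger equation, \emph{J. Evol. Equ.} 5 (2005).
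\bibitem{DNY} Y. Deng, A. Nahmod, H. Yue, Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two, \emph{Ann. of Math.} 200 (2024).
\bibitem{EPR} J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet, Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures, \emph{Comm. Math. Phys.} 201 (1999).
\bibitem{Fog} S. R. Foguel, Powers of a contraction in Hilbert space, \emph{Pacific J. Math.} 13 (1963).
\bibitem{Fr} L. Friedlander, An invariant measure for the equation $u_{tt}-u_{xx}+u^3=0$, \emph{Comm. Math. Phys.} 98 (1985).
\bibitem{FFL} J. Fritz, T. Funaki, J. Lebowitz, Stationary states of random Hamiltonian systems, \emph{Probab. Theory Related Fields} 99 (1994).
\bibitem{HM} M. Hairer, J. Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, \emph{Ann. of Math.} 164 (2006).
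\bibitem{JP} V. Jak\v{s}i\'c, C.-A. Pillet, Ergodic properties of classical dissipative systems~I, \emph{Acta Math.} 181 (1998).
\bibitem{LMW} J. Lebowitz, Ph. Mounaix, W.-M. Wang, Approach to equilibrium for the stochastic NLS, \emph{Comm. Math. Phys.} 321 (2013).
\bibitem{LRS} J. Lebowitz, H. Rose, E. Speer, Statistical mechanics of the nonlinear Schr\"odinger equation, \emph{J. Stat. Phys.} 50 (1988).
\bibitem{LLS} R. Liu, K. Lu, L. Shi, Polynomial mixing for the 3D damped cubic nonlinear Schr\"odinger equation with degenerate noise, arXiv:2609.08645.
\bibitem{LO} C. Liverani, S. Olla, Ergodicity in infinite Hamiltonian systems with conservative noise, \emph{Probab. Theory Related Fields} 106 (1996).
\bibitem{MV} H. McKean, K. Vaninsky, Statistical mechanics of nonlinear wave equations, in \emph{Trends and Perspectives in Applied Mathematics}, Springer, 1994.
\bibitem{Ner} V. Nersesyan, Polynomial mixing for the complex Ginzburg--Landau equation perturbed by a random force at random times, \emph{J. Evol. Equ.} 8 (2008).
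\bibitem{OT18} T. Oh, L. Thomann, A pedestrian approach to the invariant Gibbs measures for the 2-d defocusing nonlinear Schr\"odinger equations, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 6 (2018).
\bibitem{OT20} T. Oh, L. Thomann, Invariant Gibbs measures for the 2-d defocusing nonlinear wave equations, \emph{Ann. Fac. Sci. Toulouse Math.} 29 (2020).
\bibitem{RT} L. Rey-Bellet, L. Thomas, Low regularity solutions to a gently stochastic nonlinear wave equation in nonequilibrium statistical mechanics, \emph{Stochastic Process. Appl.} 115 (2005).
\bibitem{Sar} A. Sarychev, Controllability of the cubic Schroedinger equation via a low-dimensional source term, \emph{Math. Control Relat. Fields} 2 (2012).
\bibitem{Sim} B. Simon, \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}, Princeton University Press, 1974.
\bibitem{T20} L. Tolomeo, Unique ergodicity for a class of stochastic hyperbolic equations with additive space-time white noise, \emph{Comm. Math. Phys.} 377 (2020).
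\bibitem{T23} L. Tolomeo, Ergodicity for the hyperbolic $P(\Phi)_2$-model, preprint, 2023.
\bibitem{Zh} P. Zhidkov, An invariant measure for a nonlinear wave equation, \emph{Nonlinear Anal.} 22 (1994).
\end{thebibliography}
\end{document}
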